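\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\title{A boundary spectral inequality on random domains and boundary controls for systems of heat equations coupled by constant matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a Lebeau--Robbiano spectral inequality for normal derivatives. On almost every small smooth random perturbation of an analytic domain in $\R^N$, $N\ge2$, a sum of Dirichlet eigenfunctions with eigenvalues at most $\lambda$ is bounded by $Ce^{\lambda^{1/2+\delta}}$ times its normal derivative on any open piece of the boundary. The exponent $1/2$ is optimal, and the inequality fails on every analytic domain. On the perturbed domains, a system of heat equations coupled by constant matrices is null controllable from an arbitrarily small part of the boundary, in arbitrarily small time, if and only if a Kalman rank condition holds. For equal diffusions, its time optimal boundary controls have the finite switching structure known for interior controls.
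\end{abstract}

\section{Introduction}

The following notation is used throughout. The dimension is $N\ge2$. For a bounded smooth domain $\Omega\subset\R^N$, $\nu$ is the outer unit normal and $L=-\triangle$ is the Dirichlet Laplacian, with eigenvalues $\lambda_1<\lambda_2\le\cdots$. The span of the eigenfunctions with eigenvalues at most $\lambda$ is $E_\lambda(\Omega)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$ on the domain at hand, $B_\rho(x)$ for open balls, and $\mathbb I_n$ for the identity matrix. For $A\in\R^{n\times n}$ and $B\in\R^{n\times m}$, we set $[A|B]:=(B,AB,\dots,A^{n-1}B)$.

\subsection{Control problem}

Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Let $D,A\in\R^{n\times n}$ and $B\in\R^{n\times m}$, where the eigenvalues of $D$ have positive real parts. We study
\begin{equation}\label{sys}
\begin{cases}
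y_t=D\triangle y+Ay&\text{in }\Omega\times(0,+\infty),\\
y=\chi_\Gamma Bu&\text{on }\partial\Omega\times(0,+\infty),\\
y(0)=y_0\in L^2(\Omega;\R^n),
\end{cases}
\end{equation}
with $u\in L^\infty(0,+\infty;U)$ and $U:=L^2(\Gamma;\R^m)$. The dual state issued from $z\in L^2(\Omega;\R^n)$ is $w(t):=e^{-t(D^\top L-A^\top)}z$. A Lyapunov inner product for $D$ and the trace inequality give, for $0<t\le1$,
\begin{equation}\label{smooth}
|e^{-t(\lambda_jD^\top-A^\top)}|\le Ce^{-c\lambda_jt},\qquad
\|\partial_\nu w(t)\|_{L^2(\partial\Omega)}\le Ct^{-3/4}\|z\|.
\end{equation}
Hence \eqref{sys} has a solution $y(\cdot;y_0,u)$, continuous with values in $L^2(\Omega;\R^n)$, defined by
\begin{equation}\label{dual}
\langle y(T;y_0,u),z\rangle=\langle y_0,w(T)\rangle-\int_0^T\big\langle u(t),B^\top D^\top\partial_\nu w(T-t)\big\rangle_U\,dt .
\end{equation}
The system is \emph{null controllable at time $T$} if every $y_0$ can be steered to $y(T)=0$. The time optimal control problem is
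\[
(\mathcal{TP})_{y_0}:\quad T^*:=\inf\big\{T>0:\ y(T;y_0,u)=0\text{ for some $u$ with }\|u(t)\|_U\le1\text{ a.e.}\big\}.
\]
An admissible control is one that satisfies the constraint and reaches $0$ in finite time. It is optimal if it reaches $0$ at time $T^*$.

For interior controls, null controllability is decided by a rank condition \cite{ABDG,LiZ}, and the switching of time optimal controls is described in \cite{QWY}. For boundary controls the rank condition is not sufficient in all domains (see Section~4). We therefore ask what happens in a typical domain.

Let $\Omega_0$ be a bounded domain with real-analytic boundary. Put $b_l:=l^{\ln l}$ for integers $l\ge1$. Let $\xi=(\xi_{l,p})_{l\ge1,\,p\in\mathbb Z^N}$ be independent random vectors, uniformly distributed in $[-1,1]^N$. Define
\begin{equation}\label{random}
\Psi_\xi(x):=x+\kappa\sum_{l\ge1}e^{-b_l}\sum_{p\in\mathbb Z^N}e^{-|2^lx-p|^2}\xi_{l,p},\qquad \Omega_\xi:=\Psi_\xi(\Omega_0).
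\end{equation}
We add two comments on this model.
\begin{enumerate}
\item[($a_1$)] Since $b_l/l\to\infty$, the map $\Psi_\xi-\mathrm{id}$ is $O(\kappa)$ in every $C^k$ norm. We fix any $\kappa>0$ so small that, for all $l$ and $\xi$, the sum of the first $l$ levels, extended holomorphically to $|\mathrm{Im}\,x|<2^{-l}$, has differential of norm at most $1/2$. Then $\Psi_\xi$ is a diffeomorphism of $\R^N$ and $\Omega_\xi$ is a $C^\infty$ domain.
\item[($a_2$)] Every smooth domain is a $C^\infty$ limit of analytic ones, and $\kappa$ can be arbitrarily small. So a property that holds almost surely for all such $\Omega_0$ and $\kappa$ holds on a $C^\infty$-dense set of domains.
\end{enumerate}

\subsection{Main results}

\begin{definition}
A bounded smooth domain $\Omega$ has property $(\mathbf S)$ if, for every nonempty open $\Gamma\subset\partial\Omega$ and every $\delta>0$, there is $C>0$ such that
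\begin{equation}\label{S}
\|v\|_{L^2(\Omega)}\le Ce^{\lambda^{1/2+\delta}}\|\partial_\nu v\|_{L^2(\Gamma)}\qquad\text{for all }\lambda>0\text{ and }v\in E_\lambda(\Omega).
\end{equation}
\end{definition}

\begin{theorem}\label{T1}
For almost every $\xi$, the domain $\Omega_\xi$ has property $(\mathbf S)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\Omega$ have property $(\mathbf S)$. For all $n,m,D,A,B,\Gamma$ as above, the following are equivalent:
\begin{enumerate}
\item[(i)] $\operatorname{rank}[\lambda_jD-A\,|\,DB]=n$ for every $j\ge1$;
\item[(ii)] the system \eqref{sys} is null controllable at some time;
\item[(iii)] the system \eqref{sys} is null controllable at every time. Moreover, for each $\delta>0$ there is $C>0$ such that, for $T\le1$, the control can be chosen with $\|u\|_{L^\infty(0,T;U)}\le e^{CT^{-1-\delta}}\|y_0\|$.
\end{enumerate}
\end{theorem}

As in \cite{QWY}, let
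\[
d_A:=\min\{\pi/|\mathrm{Im}\,\mu|:\mu\text{ is an eigenvalue of }A\},
\]
with $\pi/0=+\infty$, and let $q_{A,B}$ be the largest rank of $[A|B_i]$ over the columns $B_i$ of $B$. A \emph{switching point} of a control is a time at which its two one-sided limits exist and differ.

\begin{theorem}\label{T3}
Let $\Omega$ have property $(\mathbf S)$, $D=\mathbb I_n$ and $\operatorname{rank}[A|B]=n$. Suppose that $y_0\ne0$ has an admissible control. Then:
\begin{enumerate}
\item[(i)] $(\mathcal{TP})_{y_0}$ has a unique optimal control $u^*$ on $(0,T^*)$. It satisfies $\|u^*(t)\|_U=1$ a.e., and it is real-analytic apart from finitely many switching points;
\item[(ii)] every open interval in $(0,T^*)$ of length at most $d_A$ contains at most $q_{A,B}-1$ switching points;
\item[(iii)] $u^*(\hat t^-)=-u^*(\hat t^+)$ at every switching point $\hat t$.
\end{enumerate}
\end{theorem}

These statements call for some comments.
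\begin{enumerate}
\item[($b_1$)] The inequality \eqref{S} involves neither time nor an auxiliary variable. It says, quantitatively, that the normal derivatives of the eigenfunctions are linearly independent on every piece of the boundary. It also yields boundary observation of the heat equation at a single instant (Corollary~\ref{onetime}).
\item[($b_2$)] The exponent $1/2$ cannot be lowered in any domain, and $(\mathbf S)$ fails whenever a piece of $\partial\Omega$ is analytic. Both facts are proved in Section~4.
\item[($b_3$)] One null set of parameters $\xi$ serves for all systems, all $\Gamma$ and all $T$. For $D=\mathbb I_n$, condition (i) of Theorem~\ref{T2} reads $\operatorname{rank}[A|B]=n$. No non-resonance condition, minimal time or geometric condition on $\Gamma$ appears, and $D$ need not be diagonalizable.
\item[($b_4$)] Theorem~\ref{T1} is an almost sure statement for the model \eqref{random}. It does not exhibit a particular domain with property $(\mathbf S)$, and we do not know whether \eqref{S} can hold with $e^{C\sqrt\lambda}$.
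\end{enumerate}

\subsection{Comparison with related works}

The interior spectral inequality $\|v\|\le Ce^{C\sqrt\lambda}\|v\|_{L^2(\omega)}$ comes from \cite{LR,LeZ,JL}. It holds in every smooth domain and reduces many questions on coupled systems to questions on ODEs \cite{LiZ,QWY}. The boundary estimates of \cite{LR,FI} integrate over an additional variable. That variable is also the one needed to separate the components of a system, and so these estimates do not give boundary controllability with fewer controls than equations.

On an interval, boundary controllability requires a non-resonance condition in addition to the rank condition \cite{FGT,ABGT1}, and unequal diffusions can produce a positive minimal time \cite{ABGT2}. For $N\ge2$ the problem is raised in the survey \cite{survey}. The null controllability results that we know either use a product structure \cite{BBGO,BO,ABGMT} or are transferred from wave equations under a geometric control condition \cite{AL}. Approximate controllability is treated in \cite{Olive}. Theorem~\ref{T2} needs neither a product structure nor a geometric condition. Generic perturbations of the domain have been used in control theory before \cite{OZ,PS}, but they gave qualitative spectral properties. Null controllability requires a quantitative bound at every large frequency.

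The idea behind Theorem~\ref{T1} is as follows. For $v\in E_\lambda$, all the functions $L^iv$ vanish on $\partial\Omega$, and by scalar observability the functions $\partial_\nu L^iv$ cannot all be small on $\Gamma$. A small bump of the boundary changes the component of $\partial_\nu v$ at a high frequency $R$ by an amount proportional, at leading order, to $\sum_ic_iR^{1-2i}\partial_\nu L^iv$, with all $c_i\ne0$. So if $\partial_\nu v$ is extremely small, the heights of many bumps are almost determined by $v$. There are far more independent bumps than dimensions in $E_\lambda$, and this makes the event very unlikely.

Several ingredients have known sources. That an extra boundary condition constrains the boundary is the principle of free boundary regularity \cite{KNS}. Oscillating test functions are classical in boundary determination \cite{KV}, and we build ours by the analytic WKB method \cite{Sj}. The covering argument is of the kind used for embedding theorems in \cite{SYC}. Given $(\mathbf S)$, Theorem~\ref{T2} follows the telescoping method of \cite{Miller}, and Theorem~\ref{T3} follows the scheme of \cite{QWY}, with the local maximum principle of \cite{WWXZ}.

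\subsection{Plan of this paper}

Section 2 develops the tools and the main probability estimate. The three theorems are proved in Section 3. Section 4 contains examples showing their limits.

\section{Auxiliary results}

\subsection{Scales and the coarse domain}

Fix a large integer $l$ and put
\begin{gather*}
r:=2^{-l},\qquad b:=b_l,\qquad b':=b_{7l},\qquad \eta:=e^{-b/2},\qquad \varepsilon:=e^{-4b'},\\
\lambda:=(b/l^3)^2,\qquad I:=\lfloor b/l^2\rfloor,\qquad M:=\lceil5b'\rceil .
\end{gather*}
Note that $b\le b'\le Cl^4b$. In this section, $c$ and $C$ depend only on $\Omega_0$ and $\kappa$, and all statements are for $l\ge l_0(\Omega_0,\kappa)$. \emph{The letter $Q$ denotes a quantity between $1$ and $b^C$, which may change from line to line.} Thus $\lambda,I,M\le Q$. We use constantly that, as $l\to\infty$,
\begin{equation}\label{scales}
Q=r^{-o(1)},\qquad r^{-I}=e^{o(b)},\qquad \lambda^I=e^{o(b)}.
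\end{equation}

Call $\xi_{j,p}$ \emph{coarse} if $j\le l$ and \emph{fine} otherwise. Let $\Psi^\flat$ be the map \eqref{random} with the fine variables set to zero, and let $G:=\Psi^\flat(\Omega_0)$. Then $\Omega_\xi=\Theta(G)$, where
\begin{equation}\label{Theta}
\Theta=\mathrm{id}+\kappa\sum_{j>l}e^{-b_j}\sum_p\theta_{j,p}\,\xi_{j,p},\qquad
\theta_{j,p}(x):=e^{-|2^j(\Psi^\flat)^{-1}(x)-p|^2}.
\end{equation}
We have $\|\Theta-\mathrm{id}\|_{C^2}\le C\sum_{j>l}4^je^{-b_j}\le\eta$. The domains $G$ and $\Omega_\xi$ are bounded and $C^2$, uniformly in $l$ and $\xi$. On each of them, comparison with the heat kernel of $\R^N$ gives
\begin{equation}\label{heat}
\|L^{-N}\|_{L^2\to L^\infty}\le C,\qquad \dim E_{4\lambda}\le Q,\qquad \|f\|_{L^\infty}\le Q\|f\|\quad(f\in E_{4\lambda}).
\end{equation}

\begin{lemma}\label{chart}
Let $x_0\in\partial G$. Take orthonormal coordinates $(x',x_N)$ centered at $x_0$, with the $x_N$-axis along $-\nu(x_0)$.
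\begin{enumerate}
\item[(i)] In $B_{cr}(x_0)$, $G$ is given by $x_N>\gamma(x')$. Here $\gamma$ is holomorphic in the complex ball $|x'|<cr$, $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|\nabla^2\gamma|\le C$. We call $x'$ the chart at $x_0$.
\item[(ii)] For $f\in E_{2\lambda}(G)$, the function $\partial_\nu f$, read in this chart, extends holomorphically to $|x'|<cr$ and is bounded there by $Qr^{-1}\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $|\mathrm{Im}\,x|<r$, the map $\Psi^\flat$ is holomorphic, has bounded second derivatives, and satisfies $|\nabla\Psi^\flat-\mathbb I_N|\le1/2$. So (i) follows from the analyticity of $\partial\Omega_0$ and the holomorphic implicit function theorem.

After a dilation by $1/r$, an eigenfunction $\phi\in E_{2\lambda}(G)$ solves $\triangle\phi+\mu\phi=0$ with $0\le\mu\le1$, and vanishes on a graph with uniform analytic bounds. The analytic estimates up to the boundary of \cite{MN} then give, in the original variables, $|\partial^\alpha\phi(x_0)|\le C\alpha!(C/r)^{|\alpha|}\|\phi\|_{L^\infty}$. Summing over eigenfunctions and using \eqref{heat} yields (ii), with a smaller $c$.
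\end{proof}

The next lemma finds a ball on which a nearly analytic function is nearly constant.

\begin{lemma}\label{spot}
Let $f$ be a complex function on the ball $B_\rho(0)\subset\R^{N-1}$, with $|f(0)|\ge e^{-b/5}$. Suppose that $|f-F|\le e^{-b/3}$ on this ball, where $F$ is holomorphic and bounded by $e^b$ in the complex ball of radius $2\rho$. Then there are $\omega\in\C$ and a ball of radius $\rho/Q$ in $B_\rho(0)$ such that $|\omega|\ge|f(0)|/2$ and $|f-\omega|\le|\omega|/2$ on that ball.
\end{lemma}

\begin{proof}
The Taylor polynomial $P$ of $F$ of degree $\lceil4b\rceil$ satisfies $|f-P|\le2e^{-b/3}$ on $B_\rho(0)$. Let $x_*$ maximize $|P|$ on the closed ball, and put $\omega:=P(x_*)$. Markov's inequality on a ball gives $|\nabla P|\le Cb^2|\omega|/\rho$. Hence $|P-\omega|\le|\omega|/4$ on $B_\rho(0)\cap B_{c\rho/b^2}(x_*)$. This set contains a ball of radius $\rho/Q$, and $2e^{-b/3}\le|\omega|/4$.
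\end{proof}

\subsection{Dependence of the low frequencies on the domain}

Let $\Theta$ be a map with $\|\Theta-\mathrm{id}\|_{C^2}\le\eta$. For a function $f$ on $\Theta(G)$, write $\tilde f:=f\circ\Theta$. Set
\[
\mathsf a_\Theta:=(\det\nabla\Theta)(\nabla\Theta)^{-1}(\nabla\Theta)^{-\top},\qquad
\mathcal Nf:=\mathsf a_\Theta\nabla\tilde f\cdot\nu\quad\text{on }\partial G .
\]
Thus $\mathcal Nf$ is $(\partial_\nu f)\circ\Theta$ times the surface Jacobian of $\Theta$, which is $1+O(\eta)$. Let $\Pi$ be the orthogonal projection of $L^2(G)$ onto $E_{4\lambda}(G)$, and let
\[
\mathbf c(f):=\Pi\big((L^{N+1}f)\circ\Theta\big).
\]

\begin{lemma}\label{pert}
Let $\Theta,\Theta'$ be two such maps and $\beta:=\|\Theta-\Theta'\|_{C^2}$. Let $f\in E_\lambda(\Theta(G))$ and $f'\in E_\lambda(\Theta'(G))$ have norm at most one. Then:
\begin{enumerate}
\item[(i)] $\|\mathcal Nf\|_{L^\infty}\le Q$ and $\|\mathbf c(f)\|\le Q$;
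\item[(ii)] $\|\mathcal Nf-\mathcal Nf'\|_{L^\infty}\le C\|\mathbf c(f)-\mathbf c(f')\|+Q\beta$;
\item[(iii)] there is $f^\flat\in E_{2\lambda}(G)$ with $\|f^\flat\|\le Q$ and $\|\mathcal Nf-\partial_\nu f^\flat\|_{L^\infty}\le Q\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_\Theta$ be the operator $\tilde g\mapsto(L^{-1}g)\circ\Theta$. It solves the Dirichlet problem for $-\operatorname{div}(\mathsf a_\Theta\nabla\,\cdot\,)=(\det\nabla\Theta)\tilde g$ in $G$. We apply the $C^{1,1/2}$ estimate for equations in divergence form \cite[Theorems 8.16 and 8.33]{GT} to a solution and to the difference of two solutions. This gives
\begin{equation}\label{Schauder}
\|S_\Theta\|_{L^\infty\to C^{1,1/2}}\le C,\qquad \|S_\Theta-S_{\Theta'}\|_{L^\infty\to C^{1,1/2}}\le C\beta .
\end{equation}
Together with \eqref{heat}, this proves (i).

\emph{Step 1. For $\Lambda\in\{\lambda,2\lambda\}$ and $g'\in E_\Lambda(\Theta'(G))$, the function $\tilde g'$ lies within $Q\beta\|g'\|$, in $L^2(G)$, of the pull-back of $E_{2\Lambda}(\Theta(G))$.}

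Use the norm of $L^2(G,\det\nabla\Theta\,dx)$, in which $S_\Theta$ is self-adjoint. Let $\Pi^\perp$ be the orthogonal projection onto the complement of this pull-back. Let $\sigma$ be the supremum of $\|\Pi^\perp\tilde g'\|$ over the unit ball of $E_\Lambda(\Theta'(G))$. If $g'$ is in that ball, so is $k':=Lg'/\Lambda$, and
\[
\tilde g'=\Lambda S_\Theta\tilde k'+\Lambda(S_{\Theta'}-S_\Theta)\tilde k'.
\]
The operator $S_\Theta$ commutes with $\Pi^\perp$ and has norm at most $1/(2\Lambda)$ on its range. So $\sigma\le\sigma/2+Q\beta$, by \eqref{heat} and \eqref{Schauder}.

\emph{Step 2. We prove (ii) and (iii).}

Put $\phi_j:=(L^jf)\circ\Theta-(L^jf')\circ\Theta'$. Then
\[
\phi_j=S_\Theta\phi_{j+1}+(S_\Theta-S_{\Theta'})\big((L^{j+1}f')\circ\Theta'\big).
\]
Iterating this identity and using \eqref{heat} and \eqref{Schauder}, we get
\begin{equation}\label{top}
\|\mathcal Nf-\mathcal Nf'\|_{L^\infty}\le C\|\phi_{N+1}\|+Q\beta .
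\end{equation}
The same argument proves \eqref{top} for functions in $E_{2\lambda}$ of norm at most $Q$.

By Step 1, $\phi_{N+1}$ is within $Q\beta$ of some $\phi$ in the pull-back of $E_{2\lambda}(\Theta(G))$. Step 1 for the maps $\mathrm{id}$ and $\Theta$ gives $\|\phi-\Pi\phi\|\le Q\eta\|\phi\|\le\|\phi\|/2$. Hence $\|\phi_{N+1}\|\le2\|\Pi\phi_{N+1}\|+Q\beta$, and (ii) follows from \eqref{top}.

Step 1 also provides $f^\flat\in E_{2\lambda}(G)$ with $\|(L^{N+1}f)\circ\Theta-L^{N+1}f^\flat\|\le Q\eta$. Then $\|f^\flat\|\le Q$, and \eqref{top} with $\Theta'=\mathrm{id}$ gives (iii).
\end{proof}

\subsection{Oscillating test functions}

Let $G_+:=\{x:\operatorname{dist}(x,G)\le\eta\}$. Define $c_i$ by $\sqrt{1-\mu}=\sum_{i\ge0}c_i\mu^i$. Since $|c_i|\ge ci^{-3/2}$ for $i\ge1$, we have $1/Q\le|c_i|\le1$ for $i\le M$.

\begin{lemma}\label{wkb}
Let $x_0\in\partial G$, $\tau\in[r^{-1},2r^{-1}]$ and $R:=\tau r^{-4}$. There are $W_0,\dots,W_M\in C_c^\infty(B_{r^4}(x_0);\C)$ with the following properties, where $W_{-1}:=0$.
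\begin{enumerate}
\item[(i)] $W_i=0$ on $\partial G$ for $i\ge1$.
\item[(ii)] On $G_+$, $|\nabla^jW_i|\le QR^{j-2i}$ for $j\le2$, and $|\triangle W_i+W_{i-1}|\le e^{-M}R^{-2i}$.
\item[(iii)] In the chart at $x_0$, $\nabla W_i|_{\partial G}$ extends holomorphically to $|x'|<2/R$ and is bounded there by $QR^{1-2i}$.
\item[(iv)] There are $\alpha_{ik}$, independent of $\tau$, with $|\alpha_{ik}|\le Q^k$ and
\[
\partial_\nu W_i(x_0)=R^{1-2i}\Big(c_i+\sum_{k=1}^{M+1}\alpha_{ik}\tau^{-k}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the variable $y=r^{-4}x$, in the coordinates of Lemma~\ref{chart}, and still write $\gamma$ for the rescaled graph function. It is holomorphic in the unit ball, with bounded second derivatives. Let $\mu\in\C$ satisfy $|\mu|\le1-1/M$, so that $\mathrm{Re}\sqrt{1-\mu}\ge(2M)^{-1/2}$. Dot products are bilinear. All the functions below are holomorphic in $\mu$, and all bounds are uniform in $\mu$.

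\emph{Step 1. The phase.}

For $s\in\C^{N-1}$ put $\varphi_0(s):=\mathrm is_1-s\cdot s$. Define $P(s)\in\C^N$ by
\[
P\cdot\partial_j(s,\gamma(s))=\partial_j\varphi_0\ \ (j<N),\qquad P\cdot P=-\mu,\qquad P_N(0)=-\sqrt{1-\mu}.
\]
This is a quadratic equation for $P_N$ with discriminant $4(1-\mu)+O(|s|)$. So $P$ is holomorphic and bounded for $|s|<c/M$.

The map $\Xi(s,t):=(s,\gamma(s))+tP(s)$ has Jacobian $-\sqrt{1-\mu}$ at the origin. Near the origin its second derivatives are bounded by $Q$. By the inverse function theorem, it is biholomorphic on a polydisc $\mathcal D$ of radius $1/Q$, the derivatives of $\Xi^{-1}$ up to order two are bounded by $Q$, and $\Xi(\mathcal D/2)$ contains a ball $|y|<\rho_0$. Here $\rho_0=1/Q$ does not depend on $\mu$.

Define $\varphi(\Xi(s,t)):=\varphi_0(s)-\mu t$. Since $P\cdot\partial_jP=0$, we have $\nabla\varphi=P$. Therefore
\[
\nabla\varphi\cdot\nabla\varphi=-\mu,\qquad \nabla\varphi\cdot\nabla=\partial_t .
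\]
After decreasing $\rho_0$, we have $\mathrm{Re}\,\partial_N\varphi\le-1/Q$ on $|y|<\rho_0$. On the real graph, $\mathrm{Re}\,\varphi=-|y'|^2$. Hence $\mathrm{Re}\,\varphi\le-|y|^2/Q$ for real $|y|<\rho_0/2$ above the graph. As $Q\tau r^{-4}\eta\le1$, it follows that
\begin{equation}\label{decay}
|e^{\tau\varphi}|\le Ce^{-\tau|y|^2/Q}\qquad\text{for }x\in G_+,\ |y|<\rho_0/2 .
\end{equation}

\emph{Step 2. The amplitudes.}

For $0\le k\le M$, solve
\[
2\partial_tg_k+(\triangle\varphi)g_k=-\triangle g_{k-1},
\]
with $g_{-1}=0$, $g_0|_{t=0}=1$, and $g_k|_{t=0}=0$ for $k\ge1$. In the variables $(s,t)$, the Laplacian has holomorphic coefficients bounded by $Q$. We may assume that $\mathcal D$ was chosen with $|t\triangle\varphi|\le1$ on it. At each step, shrink $\mathcal D$ by the fraction $1/(2M+4)$ of its initial radius and use Cauchy's inequalities. This gives $|\nabla^jg_k|\le Q^{k+1}$ on $|y|<\rho_0$ for $j\le2$, with the same $Q$ for all $k\le M$. The function
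\[
Y:=e^{\tau\varphi}\sum_{k=0}^M\tau^{-k}g_k
\]
satisfies $(\triangle_y+\tau^2\mu)Y=\tau^{-M}e^{\tau\varphi}\triangle g_M$. On the graph it equals $e^{\tau\varphi_0}$, which does not depend on $\mu$.

\emph{Step 3. Conclusion.}

Let $\chi$ be a standard cut-off, supported in $|y|<\rho_0/2$ and equal to one on $|y|\le\rho_0/4$. By \eqref{decay} and \eqref{scales}, on $G_+$ we have $|\nabla_x^j(\chi Y)|\le QR^j$ for $j\le2$, and
\[
|(\triangle_x+R^2\mu)(\chi Y)|\le Qr^{-8}\big((Q/\tau)^M+\tau^2e^{-\tau/Q}\big)\le e^{-M}/4 .
\]
Define $W_i$ by $\chi Y=\sum_i(R^2\mu)^iW_i$. Then (i) holds. Since $(1-1/M)^{-i}\le4$ for $i\le M$, Cauchy's inequalities in $\mu$ give (ii). They also give (iii), because $|\tau\varphi_0(s)|\le C$ for complex $|s|<2/\tau$. Finally,
\[
\partial_\nu(\chi Y)(x_0)=R\Big(\sqrt{1-\mu}-\sum_{k=0}^M\tau^{-k-1}\partial_{y_N}g_k(0)\Big).
\]
The $g_k$ do not depend on $\tau$, so taking Taylor coefficients in $\mu$ gives (iv).
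\end{proof}

Let $\mathcal T$ be the set of the $30I+1$ values of $\tau$ for which $1/(r\tau)$ runs through equally spaced points from $1/2$ to $1$.

\begin{lemma}\label{freq}
Let $x_0\in\partial G$. Let $h_1,\dots,h_M$ be numbers with $|h_i|\le Q\lambda^i$ and $\max_{i\le I}|h_i|\ge e^{-2I}$. Then there is $\tau\in\mathcal T$ such that
\[
\Big|\sum_{i=1}^Mh_i\,\partial_\nu W_i(x_0)\Big|\ge e^{-b/6}.
\]
\end{lemma}

\begin{proof}
Put $t:=1/(r\tau)$ and $u_i:=r^{10i}h_i$. By Lemma~\ref{wkb}(iv), the sum equals $R\,p(t)$, where
\[
p(t):=\sum_{i=1}^Mu_it^{2i}\Big(c_i+\sum_{k=1}^{M+1}\alpha_{ik}r^kt^k\Big)=:\sum_{j\ge2}p_jt^j .
\]
We have $|u_i|\le r^{2i}$ and $|\alpha_{ik}r^k|\le r^{3k/4}$. So $|p_j|\le r^{j/2}$.

Let $i_0$ maximize $|u_i|$ over $i\le I$. Then $|u_{i_0}|\ge r^{11I}$. Apart from $c_{i_0}u_{i_0}$, the coefficient $p_{2i_0}$ contains only terms with $i<i_0$ and $k=2(i_0-i)$. Thus
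\[
|p_{2i_0}|\ge|u_{i_0}|\,(1/Q-2r^{3/2})\ge r^{12I}.
\]
The terms of $p$ of degree greater than $30I$ contribute at most $2r^{15I}$ on $[1/2,1]$. Lagrange interpolation at our equally spaced nodes bounds each coefficient of a polynomial of degree $30I$ by $C^I$ times its largest nodal value. Hence
\[
r^{12I}\le C^I\Big(\max_{\tau\in\mathcal T}|p|+2r^{15I}\Big).
\]
So $\max_{\mathcal T}|p|\ge r^{13I}\ge e^{-b/6}$, by \eqref{scales}.
\end{proof}

\subsection{The probability estimate}

Let $\mathcal B_l$ be the set of those $\xi$ for which there exist $v\in E_\lambda(\Omega_\xi)$ with $\|v\|\le1$, a point $x\in\partial\Omega_\xi$ and an integer $0\le i_*\le I$ such that
\begin{equation}\label{bad}
|\partial_\nu L^{i_*}v(x)|\ge e^{-I},\qquad \|\partial_\nu v\|_{L^2(\partial\Omega_\xi\cap B_r(x))}\le\varepsilon .
\end{equation}

\begin{proposition}\label{prob}
For all large $l$, $\mathbb P(\mathcal B_l)\le2^{-l}$.
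\end{proposition}

\begin{proof}
We first settle measurability. Suppose that $\xi^k\to\xi$ in the product topology, and that $v^k$ lies in the unit ball of $E_\lambda(\Omega_{\xi^k})$. By the Schauder estimate, along a subsequence each $(L^iv^k)\circ\Psi_{\xi^k}$ converges in $C^1(\overline{\Omega_0})$. The limits have the form $(L^iv)\circ\Psi_\xi$, with $\|L^iv\|\le\lambda^i$ for all $i$. So $v\in E_\lambda(\Omega_\xi)$. Hence $\mathcal B_l$ is closed, and so are the events $\mathcal B(\mathcal C)$ defined below.

By Fubini's theorem, we may fix the coarse variables, and with them $G$. For $v$ in the unit ball of $E_\lambda(\Omega_\xi)$, write
\[
H_i:=\mathcal N(L^iv),\qquad \mathbf C(v):=\big(\mathbf c(\lambda^{-i}L^iv)\big)_{i=1}^M .
\]
By Lemma~\ref{pert}(i), $|H_i|\le Q\lambda^i$. The vector $\mathbf C(v)$ lies in a ball of radius $Q$ in the fixed space $E_{4\lambda}(G)^M$. Let $d\le Q$ be an integer bound for the dimension of this space, and put $J:=8d$. Lemmas~\ref{pert}(iii) and \ref{chart}(ii) show that, in every chart,
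\begin{equation}\label{near}
|H_i-H_i^\flat|\le Q\lambda^i\eta,\quad\text{with $H_i^\flat$ holomorphic and $|H_i^\flat|\le Qr^{-1}\lambda^i$ on }|x'|<cr .
\end{equation}

Fix a maximal $r^3$-separated set $\mathcal X\subset\partial G$. For each point of $\mathcal X$, fix a vector $\mathbf e$ of the standard basis of $\R^N$ with $|\mathbf e\cdot\nu|\ge N^{-1/2}$ at that point. A \emph{configuration} is a family $\mathcal C=(x_k,\tau_k,p_k)_{k=1}^J$, where the $x_k\in\mathcal X$ are distinct, $\tau_k\in\mathcal T$, $p_k\in\mathbb Z^N$ and $|\Psi^\flat(r^7p_k)-x_k|\le r^4$. There are at most $r^{-CJ}$ configurations.

For a configuration, let $\mathbf e_k$ be the vector attached to $x_k$, and let $\theta_k:=\theta_{7l,p_k}$. Let $W_i^k$ be the functions of Lemma~\ref{wkb} for $(x_k,\tau_k)$, and let $R_k:=\tau_kr^{-4}$. The $p_k$ are distinct, and
\begin{equation}\label{off}
\theta_{k'}\le e^{-b}\quad\text{on }B_{2r^4}(x_k)\quad\text{for }k'\ne k .
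\end{equation}
On $\partial G$, define
\[
F_k:=\sum_{i=1}^MH_i\,\partial_{\mathbf e_k}W_i^k .
\]
Since $R_k\ge r^{-5}$, Lemma~\ref{wkb}(ii) gives $|F_k|\le1$. Let $\mathcal B(\mathcal C)$ be the set of fine variables for which some $v$ in the unit ball of $E_\lambda(\Omega_\xi)$ satisfies, for all $k\le J$,
\begin{equation}\label{AB}
\Big|\int_{\partial G}\theta_kF_k\Big|\ge e^{-b/4},\qquad
\Big|\sum_{i=1}^M\int_{\partial G}H_i\,(W_i^k\circ\Theta)\Big|\le2\varepsilon .
\end{equation}
Steps 1 and 2 show that every $\xi\in\mathcal B_l$ belongs to some $\mathcal B(\mathcal C)$. Steps 3 and 4 estimate the probability of $\mathcal B(\mathcal C)$.

\medskip
\emph{Step 1. Given \eqref{bad}, we choose a configuration satisfying the first inequality in \eqref{AB}.}

Apply Lemma~\ref{spot} to $H_{i_*}$ in the chart at $\Theta^{-1}(x)$, with $\rho$ a small multiple of $r$. Its hypotheses follow from \eqref{near} and \eqref{scales}. We obtain a boundary ball of radius $r/Q$, contained in $B_{r/2}(x)$, on which $|H_{i_*}|\ge e^{-2I}$. By the second inequality in \eqref{bad}, $i_*\ne0$. Since $N\ge2$ and $J\le Q$, this ball contains $J$ distinct points $x_k$ of $\mathcal X$.

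For each $k$, apply Lemma~\ref{freq} to $h_i=H_i(x_k)$, and let $\tau_k$ be the resulting frequency. For $i\ge1$, $W_i^k$ vanishes on $\partial G$, so $\partial_{\mathbf e_k}W_i^k=(\mathbf e_k\cdot\nu)\partial_\nu W_i^k$ there. Thus $|F_k(x_k)|\ge e^{-b/5}$.

By \eqref{near} and Lemma~\ref{wkb}(iii), we can apply Lemma~\ref{spot} to $F_k$ in the chart at $x_k$, with $\rho=1/R_k$. We get $\omega_k\in\C$ and a point $q_k\in\partial G\cap B_{2r^5}(x_k)$ such that
\[
|\omega_k|\ge e^{-b/5}/2,\qquad |F_k-\omega_k|\le|\omega_k|/2\quad\text{on }\partial G\cap B_{r^6}(q_k).
\]
Let $p_k$ be a lattice point nearest to $r^{-7}(\Psi^\flat)^{-1}(q_k)$. Then $\theta_k\ge c$ on $B_{r^7}(q_k)$, and $\theta_k\le e^{-cr^{-2}}$ outside $B_{r^6}(q_k)$. As $\theta_k>0$,
\[
\Big|\int_{\partial G}\theta_kF_k\Big|\ge c|\omega_k|r^{7(N-1)}-Ce^{-cr^{-2}}\ge e^{-b/4}.
\]

\emph{Step 2. This configuration satisfies the second inequality in \eqref{AB}.}

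Every $L^iv$ vanishes on $\partial\Omega_\xi$. Green's formula therefore gives
\[
\sum_{i=0}^M\int_{\partial\Omega_\xi}(\partial_\nu L^iv)\,W_i^k
=-\sum_{i=0}^M\int_{\Omega_\xi}L^iv\,(\triangle W_i^k+W_{i-1}^k)-\int_{\Omega_\xi}L^{M+1}v\;W_M^k .
\]
Since $\Omega_\xi\subset G_+$ and $\|L^iv\|\le\lambda^i$, Lemma~\ref{wkb}(ii) bounds the right side by $Ce^{-M}\le\varepsilon$. The function $W_0^k$ is supported in $B_{r^4}(x_k)\subset B_r(x)$ and is bounded by $Q$ on $G_+$. So, by \eqref{bad}, the term $i=0$ on the left is at most $\varepsilon$. The other terms on the left form the sum in \eqref{AB}.

\medskip
\emph{Step 3. The vector $\mathbf C(v)$ almost determines the heights of the $J$ bumps.}

Fix a configuration. Freeze all the fine variables except $\zeta_k:=\xi_{7l,p_k}\cdot\mathbf e_k$, $k\le J$. The vector $\zeta$ is uniformly distributed in $[-1,1]^J$. Suppose that $(\zeta,v)$ and $(\zeta',v')$ both satisfy \eqref{AB}, and that $\|\mathbf C(v)-\mathbf C(v')\|\le\varepsilon$. We claim that
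\begin{equation}\label{claim}
s:=\max_k|\zeta_k-\zeta_k'|\le\varepsilon^{1/2}.
\end{equation}
Put $a:=\kappa e^{-b'}$. By \eqref{Theta},
\[
\Theta-\Theta'=a\sum_{k}(\zeta_k-\zeta_k')\theta_k\mathbf e_k,\qquad
|\Theta-\Theta'|\le Cas,\qquad \beta\le Cr^{-14}as .
\]
Choose $k$ with $|\zeta_k-\zeta'_k|=s$, and write $W_i=W_i^k$ and $R=R_k$. Subtracting the two sums in \eqref{AB} gives $|\Sigma_1+\Sigma_2|\le4\varepsilon$, where
\[
\Sigma_1:=\sum_{i=1}^M\int_{\partial G}H_i\,(W_i\circ\Theta-W_i\circ\Theta'),\qquad
\Sigma_2:=\sum_{i=1}^M\int_{\partial G}(H_i-H_i')\,W_i\circ\Theta'.
\]
Both $\Theta$ and $\Theta'$ move points by at most $\eta$. So Lemma~\ref{wkb}(ii) gives, on $\partial G$,
\[
W_i\circ\Theta-W_i\circ\Theta'=\nabla W_i\cdot(\Theta-\Theta')+O(QR^{2-2i}\eta\,as).
\]
With \eqref{off} and the first inequality in \eqref{AB}, this yields
\[
|\Sigma_1|\ge(e^{-b/4}-Q\eta)\,as .
\]
For $i\ge1$, $W_i$ vanishes on $\partial G$, so $|W_i\circ\Theta'|\le QR^{1-2i}\eta$ there. By Lemma~\ref{pert}(ii), $|H_i-H_i'|\le\lambda^i(C\varepsilon+Q\beta)$. Hence
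\[
|\Sigma_2|\le\varepsilon+r^{-15}\eta\,as .
\]
Since $\eta=e^{-b/2}$, we conclude that $e^{-b/4}as\le10\varepsilon$. Thus $s\le10\kappa^{-1}e^{b/4-3b'}\le e^{-2b'}$, which is \eqref{claim}.

\medskip
\emph{Step 4. We conclude by a covering argument.}

The range of $\mathbf C$ is covered by $(Q/\varepsilon)^d\le\varepsilon^{-J/4}$ sets of diameter $\varepsilon$. By Step 3, the section of $\mathcal B(\mathcal C)$ in the variable $\zeta$ is covered by the same number of cubes of side $\varepsilon^{1/2}$. By Fubini's theorem,
\[
\mathbb P(\mathcal B(\mathcal C))\le\varepsilon^{-J/4}\varepsilon^{J/2}=e^{-b'J}.
\]
Summing over the configurations, we find that the conditional probability of $\mathcal B_l$ is at most $(r^{-C}e^{-b'})^J\le r$. This bound is uniform in the coarse variables.
\end{proof}

\section{Proof of main results}

We use the boundary observability of the scalar heat equation \cite{LR,FI,FCZ} (see also \cite[Section 3.2]{WZ}). For a bounded smooth domain $\Omega$ and a nonempty open $\Gamma'\subset\partial\Omega$, there is $C>0$ such that
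\begin{equation}\label{obs}
\|e^{-TL}v\|\le Ce^{C/T}\|\partial_\nu e^{-tL}v\|_{L^2(\Gamma'\times(0,T))}\qquad(0<T\le1,\ v\in L^2(\Omega)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{prob} and the Borel--Cantelli lemma, almost every $\xi$ belongs to only finitely many $\mathcal B_l$. Fix such a $\xi$, a nonempty open $\Gamma\subset\partial\Omega_\xi$, and a nonempty open $\Gamma'\Subset\Gamma$. From now on, constants may depend on these data. Let $l$ be large, keep the notation of Section 2, and put $K:=\sqrt\lambda$. Let $v\in E_\lambda(\Omega_\xi)$ with $\|v\|=1$.

We claim that $|\partial_\nu L^iv(x)|\ge e^{-I}$ for some $i\le I$ and some $x\in\Gamma'$. Suppose not. Recall that $|\partial_\nu L^iv|\le QK^{2i}$ for all $i$, and that $I/K\to\infty$. Expanding the exponential, we get on $\Gamma'\times(0,1/K)$
\[
|\partial_\nu e^{-tL}v|\le e^{1-I}+Q\sum_{i>I}\frac{K^i}{i!}\le Ce^{-I}.
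\]
Then \eqref{obs} with $T=1/K$ gives $e^{-K}\le Ce^{CK-I}$, which is false for large $l$. This proves the claim.

For large $l$ we have $\xi\notin\mathcal B_l$ and $\partial\Omega_\xi\cap B_r(x)\subset\Gamma$. Hence
\[
\|\partial_\nu v\|_{L^2(\Gamma)}\ge e^{-4b'}\ge\exp(-Cl^7\sqrt\lambda).
\]
As $l\to\infty$, we have $\lambda\to\infty$ and $l=\lambda^{o(1)}$, and the ratio of consecutive values of $\lambda$ tends to one. Since the spaces $E_\lambda$ increase with $\lambda$, \eqref{S} follows for all $\lambda>0$.
\end{proof}

In the remaining proofs, $\lambda$ is again a free parameter.

\begin{proof}[Proof of Theorem~\ref{T2}]
Write $\mathcal M:=D^\top L-A^\top$ and $\mathcal O:=B^\top D^\top$. Clearly (iii) implies (ii).

Suppose that (i) fails for some $j$. Then there is $z\ne0$, the product of the $j$-th eigenfunction and a constant vector, such that $\mathcal Ow\equiv0$. For $y_0=w(T)$, \eqref{dual} gives $\langle y(T),z\rangle=\|w(T)\|^2\ne0$ for every control. So (ii) implies (i).

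We now assume (i) and prove (iii). Fix $\alpha\in(1/2,1)$.

\emph{Step 1. For large $\lambda$ and $z\in E_\lambda(\Omega)^n$,}
\begin{equation}\label{low}
\|z\|\le e^{\lambda^\alpha}\int_0^{1/\lambda}\|\mathcal O\partial_\nu w(t)\|_U\,dt .
\end{equation}
The Gram determinant of the rows of $[\mu D-A|DB]$ is a polynomial in $\mu$. It is positive at every $\lambda_j$, and so it is bounded below on $\{\lambda_j\}$. Hence there is $k_0\ge0$ such that
\[
\|z\|\le C\lambda^{k_0}\sum_{i<n}\|\mathcal O\mathcal M^iz\| .
\]
For $0<s\le1/\lambda$, Taylor's formula and the equivalence of norms on polynomials of degree less than $n$ give
\[
\sum_{i<n}s^i\|\mathcal O\mathcal M^iz\|\le\frac Cs\int_0^s\|\mathcal Ow(t)\|\,dt+C(s\lambda)^n\|z\| .
\]
Taking $s=\lambda^{-k_0-n-1}$ and absorbing the last term, we get $\|z\|\le\lambda^C\int_0^{1/\lambda}\|\mathcal Ow(t)\|\,dt$. Each component of $\mathcal Ow(t)$ lies in $E_\lambda(\Omega)$. So \eqref{low} follows from \eqref{S} with $\delta<\alpha-1/2$.

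\emph{Step 2. We prove the observability inequality.}

Let $0<S\le1$ and $z\in L^2(\Omega;\R^n)$. Put $\lambda(S):=(\Lambda/S)^{1/(1-\alpha)}$, with $\Lambda$ large. Then $\lambda S=\Lambda\lambda^\alpha\ge2$. Split $w$ into its frequencies up to $\lambda$ and above $\lambda$. Apply \eqref{low} to the first part, starting from time $S/2$, and estimate the second part by \eqref{smooth}. This gives
\[
\|w(S)\|\le Ce^{\lambda^\alpha}\Big(\int_0^S\|\mathcal O\partial_\nu w\|_U\,dt+e^{-c\Lambda\lambda^\alpha}\|z\|\Big),
\]
where $c$ and $C$ do not depend on $\Lambda$. Let $g(S):=\exp(-2\lambda(S)^\alpha)$. If $\Lambda$ is large enough, then, after a translation in time,
\[
g(S)\|w(2S)\|-g(S/2)\|w(S)\|\le\int_S^{2S}\|\mathcal O\partial_\nu w\|_U\,dt .
\]
For $T\le1$, we sum this over $S=2^{-j}T$, $j\ge1$, and obtain
\[
\|w(T)\|\le\exp\big(CT^{-\alpha/(1-\alpha)}\big)\int_0^T\|\mathcal O\partial_\nu w\|_U\,dt .
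\]
By \eqref{dual} and the Hahn--Banach theorem in $L^1(0,T;U)$, there is a null control with the corresponding bound. Choosing $\alpha$ close to $1/2$ gives the estimate in (iii). For $T>1$, extend a control on $(0,1)$ by zero.
\end{proof}

\begin{corollary}\label{onetime}
Let $\Omega$ have property $(\mathbf S)$, let $\Gamma\subset\partial\Omega$ be nonempty and open, and let $\delta>0$. There is $C>0$ such that
\[
\|e^{-TL}z\|\le e^{CT^{-1-\delta}}\|\partial_\nu e^{-TL}z\|_{L^2(\Gamma)}^{1/2}\|z\|^{1/2}\qquad(0<T\le1,\ z\in L^2(\Omega)).
\]
In particular, if $\partial_\nu e^{-TL}z=0$ on $\Gamma$ for one $T>0$, then $z=0$.
\end{corollary}

\begin{proof}
Let $\|z\|=1$, $v:=e^{-TL}z$ and $\alpha:=(1+\delta)/(2+\delta)$. We may assume that $\|\partial_\nu v\|_{L^2(\Gamma)}<1$. Splitting $v$ at any frequency $\lambda>0$ and using \eqref{S}, we get
\[
\|v\|\le Ce^{\lambda^\alpha}\big(\|\partial_\nu v\|_{L^2(\Gamma)}+T^{-3/4}e^{-\lambda T/2}\big).
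\]
By Young's inequality, $\lambda^\alpha\le\lambda T/4+CT^{-1-\delta}$. Now take $e^{-\lambda T/2}=\|\partial_\nu v\|_{L^2(\Gamma)}$, or let $\lambda\to\infty$ if this norm is zero. The last assertion follows because $e^{-TL}$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Take a minimizing sequence of admissible controls, each extended by zero after it reaches the origin. By \eqref{dual} and the continuity of $y$, any weak-$*$ limit point is optimal. Also $T^*>0$, because $y_0\ne0$. Fix $T\in(0,T^*)$.

\emph{Step 1. The local maximum principle.}

Let $\mathcal R$ be the set of states reached from $y_0$ at time $T$ under the constraint. Let $\mathcal Z$ be the set of states that can be steered to $0$ in time $T^*-T$ under the constraint. Both sets are convex, and $\mathcal Z$ has nonempty interior by Theorem~\ref{T2}.

If some $y(T;y_0,u)\in\mathcal R$ were interior to $\mathcal Z$, then $y(T-s;y_0,u)\in\mathcal Z$ for small $s>0$. The origin would then be reached at time $T^*-s$, which is impossible. So there is $z\ne0$ with $\sup_{\mathcal R}\langle\cdot,z\rangle\le\inf_{\mathcal Z}\langle\cdot,z\rangle$.

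For every optimal control $u^*$, the state $y(T;y_0,u^*)$ lies in $\mathcal R\cap\mathcal Z$. It therefore maximizes $\langle\cdot,z\rangle$ over $\mathcal R$. By \eqref{dual},
\begin{equation}\label{pmp}
u^*(t)=-\frac{f(t)}{\|f(t)\|_U}\quad\text{for a.e. $t\in(0,T)$ with }f(t)\ne0,
\end{equation}
where
\[
f(t):=\partial_\nu e^{-(T-t)L}\big(B^\top e^{(T-t)A^\top}z\big)\big|_\Gamma .
\]

\emph{Step 2. The zeros of $f$.}

If $f(t)=0$ with $t<T$, then $B^\top e^{(T-t)A^\top}z=0$ in $\Omega$, by Corollary~\ref{onetime}. We use the following result of \cite{QW}, in the form recalled in \cite[Section 2.3]{QWY}. If $q=q_{A,B}$ and $s_1<\dots<s_q$ satisfy $s_q-s_1<d_A$, then
\[
\operatorname{rank}(e^{s_1A}B,\dots,e^{s_qA}B)=\operatorname{rank}[A|B].
\]
This rank is $n$, and $z\ne0$. So $f$ has at most $q_{A,B}-1$ zeros in any open subinterval of $(0,T)$ of length at most $d_A$.

\emph{Step 3. Conclusion.}

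By Step 2, \eqref{pmp} determines $u^*$ a.e.\ on $(0,T)$ and shows that it has norm one. The function $f$ is real-analytic for $t<T$. Near a zero $\hat t$, write $f(t)=(t-\hat t)^kf_1(t)$, with $f_1$ analytic and $f_1(\hat t)\ne0$. If $k$ is even, then $u^*$ is analytic at $\hat t$. If $k$ is odd, its one-sided limits at $\hat t$ are opposite. The bound in Step 2 does not depend on $T$. Letting $T\uparrow T^*$ proves (i)--(iii).
\end{proof}

\section{Examples}

The first example shows that Theorem~\ref{T2} needs a hypothesis on the domain. The other two prove the assertions in ($b_2$).

\medskip
\noindent\textbf{Example 1.} Let $\Omega$ be the unit ball of $\R^3$ and $\Gamma=\partial\Omega$. The eigenfunctions $\phi_j=\sin(j\pi|x|)/|x|$ have eigenvalues $j^2\pi^2$, and $\partial_\nu\phi_j=(-1)^jj\pi$. Take
\[
D=\mathbb I_2,\qquad A=\begin{pmatrix}0&0\\0&3\pi^2\end{pmatrix},\qquad B=\begin{pmatrix}1\\1\end{pmatrix}.
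\]
Then $\operatorname{rank}[A|B]=2$. However, $w(t)=e^{-\pi^2t}(2\phi_1,\phi_2)^\top$ is a dual state with $B^\top\partial_\nu w\equiv0$. So \eqref{sys} is not null controllable at any time, even from the whole boundary. By Theorems~\ref{T1} and \ref{T2}, on almost every perturbation \eqref{random} of this ball, the same system is null controllable at every time and from every nonempty open $\Gamma$.

\medskip
\noindent\textbf{Example 2.} Let $\partial\Omega$ be analytic near a point $x_0$, and let $v\in E_\lambda(\Omega)$ with $\|v\|=1$. The function $\cosh(s\sqrt L)v$ is harmonic in $\Omega\times(-1,1)$, vanishes on the lateral boundary, and is bounded by $Ce^{C\sqrt\lambda}$. By \cite{MN}, in a chart at $x_0$, $\partial_\nu v$ extends holomorphically to a complex ball of radius $2\rho$ independent of $\lambda$, with a bound of the same form.

Since $\dim E_\lambda\ge c\lambda^{N/2}$ for large $\lambda$, we can choose $v$ so that $\partial_\nu v$ vanishes at $x_0$ to order $c\lambda^{N/(2N-2)}$. By the Schwarz lemma, on the ball of radius $\rho$,
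\[
|\partial_\nu v|\le C\exp\big(C\sqrt\lambda-c\lambda^{N/(2N-2)}\big).
\]
As $N/(2N-2)>1/2$, property $(\mathbf S)$ fails.

\medskip
\noindent\textbf{Example 3.} This is the heat kernel argument of \cite{JL}. Let $\Omega$ be any bounded smooth domain, $x_0\in\Omega$ and $t=\lambda^{-1/2}$. Let $v$ be the projection onto $E_\lambda(\Omega)$ of the Dirichlet heat kernel $p_t(x_0,\cdot)$. Its component along the first eigenfunction shows that $\|v\|\ge c$ for large $\lambda$.

The Gaussian bound and the boundary gradient estimate give $|\partial_\nu p_t(x_0,\cdot)|\le Ce^{-c/t}$. The normal derivative of the discarded part has norm at most $Ct^{-C}e^{-\lambda t/2}$. Hence
\[
\|\partial_\nu v\|_{L^2(\partial\Omega)}\le Ce^{-c\sqrt\lambda}\|v\| .
\]
So the exponent $1/2$ in \eqref{S} cannot be lowered, even when $\Gamma=\partial\Omega$.

\begin{thebibliography}{99}
\bibitem{AL} F. Alabau-Boussouira, M. L\'eautaud, Indirect controllability of locally coupled wave-type systems and applications, J. Math. Pures Appl. 99 (2013).
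\bibitem{ABDG} F. Ammar-Khodja, A. Benabdallah, C. Dupaix, M. Gonz\'alez-Burgos, A Kalman rank condition for the localized distributed controllability of a class of linear parabolic systems, J. Evol. Equ. 9 (2009).
\bibitem{ABGMT} F. Ammar-Khodja, A. Benabdallah, M. Gonz\'alez-Burgos, M. Morancey, L. de Teresa, New results on biorthogonal families in cylindrical domains and controllability consequences, arXiv:2406.05104.
\bibitem{ABGT1} F. Ammar-Khodja, A. Benabdallah, M. Gonz\'alez-Burgos, L. de Teresa, The Kalman condition for the boundary controllability of coupled parabolic systems, J. Math. Pures Appl. 96 (2011).
\bibitem{survey} F. Ammar-Khodja, A. Benabdallah, M. Gonz\'alez-Burgos, L. de Teresa, Recent results on the controllability of linear coupled parabolic problems: a survey, Math. Control Relat. Fields 1 (2011).
\bibitem{ABGT2} F. Ammar-Khodja, A. Benabdallah, M. Gonz\'alez-Burgos, L. de Teresa, Minimal time for the null controllability of parabolic systems: the effect of the condensation index of complex sequences, J. Funct. Anal. 267 (2014).
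\bibitem{BBGO} A. Benabdallah, F. Boyer, M. Gonz\'alez-Burgos, G. Olive, Sharp estimates of the one-dimensional boundary control cost for parabolic systems and application to the $N$-dimensional boundary null controllability in cylindrical domains, SIAM J. Control Optim. 52 (2014).
\bibitem{BO} F. Boyer, G. Olive, Boundary null controllability of some multi-dimensional linear parabolic systems by the moment method, Ann. Inst. Fourier 74 (2024).
\bibitem{FGT} E. Fern\'andez-Cara, M. Gonz\'alez-Burgos, L. de Teresa, Boundary controllability of parabolic coupled equations, J. Funct. Anal. 259 (2010).
\bibitem{FCZ} E. Fern\'andez-Cara, E. Zuazua, The cost of approximate controllability for heat equations: the linear case, Adv. Differential Equations 5 (2000).
\bibitem{FI} A. Fursikov, O. Imanuvilov, Controllability of Evolution Equations, Seoul National University, 1996.
\bibitem{GT} D. Gilbarg, N. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.
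\bibitem{JL} D. Jerison, G. Lebeau, Nodal sets of sums of eigenfunctions, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999.
\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, J. Spruck, Regularity in elliptic free boundary problems I, J. Analyse Math. 34 (1978).
\bibitem{KV} R. Kohn, M. Vogelius, Determining conductivity by boundary measurements, Comm. Pure Appl. Math. 37 (1984).
\bibitem{LR} G. Lebeau, L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, Comm. Partial Differential Equations 20 (1995).
\bibitem{LeZ} G. Lebeau, E. Zuazua, Null-controllability of a system of linear thermoelasticity, Arch. Rational Mech. Anal. 141 (1998).
\bibitem{LiZ} P. Lissy, E. Zuazua, Internal observability for coupled systems of linear partial differential equations, SIAM J. Control Optim. 57 (2019).
\bibitem{Miller} L. Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, Discrete Contin. Dyn. Syst. Ser. B 14 (2010).
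\bibitem{MN} C. Morrey, L. Nirenberg, On the analyticity of the solutions of linear elliptic systems of partial differential equations, Comm. Pure Appl. Math. 10 (1957).
\bibitem{Olive} G. Olive, Boundary approximate controllability of some linear parabolic systems, Evol. Equ. Control Theory 3 (2014).
\bibitem{OZ} J. Ortega, E. Zuazua, Generic simplicity of the spectrum and stabilization for a plate equation, SIAM J. Control Optim. 39 (2000).
\bibitem{PS} Y. Privat, M. Sigalotti, The squares of the Laplacian-Dirichlet eigenfunctions are generically linearly independent, ESAIM Control Optim. Calc. Var. 16 (2010).
\bibitem{QW} S. Qin, G. Wang, Controllability of impulse controlled systems of heat equations coupled by constant matrices, J. Differential Equations 263 (2017).
\bibitem{QWY} S. Qin, G. Wang, H. Yu, Switching properties of time optimal controls for systems of heat equations coupled by constant matrices, arXiv:2007.13948.
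\bibitem{SYC} T. Sauer, J. Yorke, M. Casdagli, Embedology, J. Stat. Phys. 65 (1991).
\bibitem{Sj} J. Sj\"ostrand, Singularit\'es analytiques microlocales, Ast\'erisque 95 (1982).
\bibitem{WWXZ} G. Wang, L. Wang, Y. Xu, Y. Zhang, Time Optimal Control of Evolution Equations, Birkh\"auser, 2018.
\bibitem{WZ} G. Wang, C. Zhang, Observability inequalities from measurable sets for some evolution equations, arXiv:1406.3422.
\end{thebibliography}

\end{document}
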